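# Contact angle hysteresis occurs on every heterogeneous periodic wall in the Wenzel regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a capillary interface in $\mathbb R^3$ resting on a smooth periodic wall, which may be both rough and chemically patterned. In the Wenzel regime, we prove that the homogeneous plane is the only wall without contact angle hysteresis. On any other wall there is a rational direction in which a whole interval of apparent angles is realized by equilibria.

**Résumé.** *L'hystérésis de l'angle de contact sur les parois périodiques hétérogènes.* Dans le régime de Wenzel, nous montrons que le plan homogène est la seule paroi périodique régulière sans hystérésis de l'angle de contact.

## Version française abrégée

Une interface capillaire à l'équilibre est une surface minimale qui rencontre la paroi selon l'angle de Young. Nous supposons la paroi et cet angle périodiques et réguliers, et nous nous plaçons dans le régime de Wenzel (hypothèses **(H1)**-**(H2)**). Si la paroi n'est pas un plan homogène, il existe une direction rationnelle dans laquelle tous les angles apparents voisins de l'angle homogénéisé sont réalisés par des équilibres (Théorème 1.1).

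En l'absence d'hystérésis, les équilibres de chaque direction rationnelle feuillettent le domaine fluide. Nous comparons ces feuilletages entre eux. Une inégalité intégrale montre alors que la paroi est plane et que l'angle de Young est constant (Théorème 1.2).

## 1. Introduction: the main results

This paper asks whether a heterogeneous solid surface can be free of contact angle hysteresis. We show that it cannot, for smooth periodic walls in the Wenzel regime. In particular, roughness and chemical patterning never compensate each other.

The fluids occupy $\Omega=\{x=(x',x_3):x_3>g(x')\}$. We write $N$ for the upward unit normal to the wall $\partial\Omega$, and $\theta:\partial\Omega\to(0,\pi)$ for the Young angle. A liquid region $L\subset\Omega$, with outer normal $\nu$, has energy
$$J(L;U)=\mathcal H^2(\partial^*L\cap\Omega\cap U)-\int_{\partial^*L\cap\partial\Omega\cap U}\cos\theta$$
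in a bounded open set $U$. It is an *equilibrium* if its interface $\Sigma=\overline{\partial L\cap\Omega}$ is smooth and
$$\Sigma\text{ is minimal},\qquad \nu\cdot N=\cos\theta\quad\text{on }\Sigma\cap\partial\Omega. \tag{1}$$
For $e\in S^1$ and $\vartheta\in(0,\pi)$, put $n(e,\vartheta)=(e\sin\vartheta,\cos\vartheta)$. We say that $L$ has *direction* $e$ and *apparent angle* $\vartheta$ if it lies between two half-spaces with outer normal $n(e,\vartheta)$. Half-spaces are always intersected with $\Omega$. Hysteresis means that several apparent angles occur for the same direction.

Let us review earlier work. Global minimizers select a single homogenized angle, as shown by Alberti and DeSimone [2] and by Caffarelli and Mellet [9]. Hysteresis concerns the other equilibria. It was analysed formally for isolated defects by Joanny and de Gennes [18], and rigorous examples were given in [10].

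More is known for the simpler one-phase Bernoulli model. Its pinning intervals were studied by Caffarelli and Lee [8], Kim [19] and Feldman [14]. Feldman and Kim [15] recently proved that they are nontrivial for a generic family of dilute defects. For the full capillary problem, the description of these intervals is pointed out as a difficult problem in [16], and they are computed numerically in [20]. These works exhibit hysteresis for particular or generic patterns, and do not exclude exceptional ones.

Our question is also an analogue of E. Hopf's theorem on tori without conjugate points [17]. Such analogues can fail for surfaces: Nguyen [24] and Marques, Neves and Sun [21] answered a question of Bangert with non-flat tori foliated by minimal hypersurfaces in every direction.

We make two assumptions.

**(H1)** The functions $g$ and $\theta$ are $C^\infty$ and $\mathbb Z^2$-periodic.

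**(H2)** There is a smooth periodic divergence-free field $Y$ on $\overline\Omega$ such that $\sup|Y|<1$, $Y\cdot N=\cos\theta$ on $\partial\Omega$, and $Y$ is constant and vertical for large $x_3$.

Assumption (H2) expresses the Wenzel regime, in which neither fluid gains by filling the valleys of the wall. It holds whenever $|\cos\theta|\sqrt{1+|\nabla g|^2}<1$, and thus for all flat walls (see Section 8). The constant value of $Y$ is $(0,0,\cos\bar\theta)$, where
$$\cos\bar\theta=\int_{\partial\Omega/\mathbb Z^2}\cos\theta$$
defines the homogenized angle.

**Theorem 1.1.** *Assume* (H1)-(H2), *and that $g$ and $\theta$ are not both constant. Then there are a rational direction $e$ and $\varepsilon>0$ such that every $\vartheta\in(\bar\theta-\varepsilon,\bar\theta+\varepsilon)$ is the apparent angle of an equilibrium with direction $e$. This equilibrium is periodic along $e^\perp$ and minimizes $J$ in all sufficiently small balls.*

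Write $n^e=n(e,\bar\theta)$. We call a rational direction $e$ *free* if there is $\Theta^e\in C^\infty(\overline\Omega)$ such that:

- $\Theta^e$ has no critical point, and its sublevel sets are equilibria;
- $\Theta^e-n^e\cdot x$ is periodic and tends to $0$, together with its gradient, as $x_3\to\infty$.

**Theorem 1.2.** *Assume* (H1)-(H2). *If every rational direction is free, then $g$ and $\theta$ are constant.*

No regularity with respect to $e$ is assumed in Theorem 1.2, and this is the main difficulty. Section 2 reduces Theorem 1.1 to Theorem 1.2, which is proved in Sections 3–6.

## 2. On minimizers with a rational direction

We use the following standard facts.

- By Taylor [25] and De Philippis–Maggi [12], followed by Schauder estimates, a minimizer of $J$ in a ball of $\mathbb R^3$ has an interface which is smooth up to the wall and satisfies (1). Uniform density and regularity estimates hold in smaller balls. Limits in $L^1$ of minimizers are minimizers, and the interfaces converge smoothly.
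- Two nested equilibria whose connected interfaces touch are equal, by the strong maximum principle and Hopf's lemma.
- The energy is submodular: $J(L\cup L')+J(L\cap L')\le J(L)+J(L')$.
- If $\operatorname{div}X=0$ and $X\cdot N=\cos\theta$, then $\int_{\partial^*L\cap\Omega}(1-X\cdot\nu)$ and $J$ change by the same amount under compact perturbations.

For rational $e$, let $p\in\mathbb Z^2$ be primitive and orthogonal to $e$, and let $\Omega_p=\Omega/\mathbb Zp$. A minimizer under compact perturbations, in $\Omega$ or in $\Omega_p$, is called *tame* if it has an apparent angle and its interface is a graph over the corresponding plane above some height.

**Lemma 2.1.** *A tame minimizer has a connected interface. If $L$, $L'$ and $L\cup L'$ are tame, with the same direction and angle, then $L$ and $L'$ are nested.*

**Proof.** Let $L_0$ be bounded only by the component of the interface that contains the graph. Then $L\triangle L_0$ stays within bounded distance of a horizontal line. Replace $L$ by $L_0$ in a large bounded region, and compute the energy with $X=Y$. The cut costs $O(1)$, and we gain a fixed multiple of the area of the other components in that region.

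These components therefore have finite area, and are bounded by the density estimates. The cut can then be made at no cost, so they do not exist.

At large heights, the interface of $L\cup L'$ is the maximum of two minimal graphs. By the strong maximum principle it equals one of them. Unique continuation gives $L\cup L'\in\{L,L'\}$. ∎

**Proposition 2.2.** *If the rational direction $e$ is not free, the conclusion of Theorem 1.1 holds for $e$.*

**Proof.** We adapt the constructions of Moser [22] and Caffarelli–de la Llave [11]. We work in $\Omega_p$ and set $P_t=\{n^e\cdot x<t\}$.

*Step 1: a finite energy.* Take $T$ large, and a smooth cutoff $\zeta$ increasing from $0$ at $T+1$ to $1$ at $T+2$. Put
$$X_\vartheta=Y+\zeta(x_3)\big(n(e,\vartheta)-Y\big),\qquad X=X_{\bar\theta},\qquad E(L)=\int_{\partial^*L\cap\Omega_p}(1-X\cdot\nu).$$
Then $|X_\vartheta|\le1$, $\operatorname{div}X=0$, and $E$ controls the area in $\{x_3<T+1\}$. Let $\mathcal A$ consist of the sets of finite energy which lie between two of the $P_t$ in $\{x_3>T\}$. Let $\mathcal M$ be the set of minimizers of $E$ in $\mathcal A$.

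If $L\in\mathcal A$, the relative isoperimetric inequality shows that $L\triangle P_0$ has finite volume below height $T+1$. Hence $E((L\cup P_{-t})\cap P_t)\le E(L)+o(1)$ along some sequence $t\to\infty$.

By the density estimates and $\varepsilon$-regularity, the elements of $\mathcal M$ are tame. Changing $T$ alters $E$ only by a constant on sets lying between two of the $P_t$, so $\mathcal M$ does not depend on $T$.

We also record a *cutting principle*. Above a level $x_3=h\ge T$, the energy is $\int(1-n^e\cdot\nu)$ plus a term depending only on the trace at that level. If this trace lies between $P_t$ and $P_{t'}$, then replacing $L$ by $(L\cup P_t)\cap P_{t'}$ above that level strictly lowers the energy, unless it leaves $L$ unchanged.

*Step 2: existence.* Let $L_M$ be the smallest minimizer of $E$ under the constraint $P_{-M}\subset L\subset P_M$. Submodularity and invariance under the lattice give
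$$L_M\subset L_M+m\qquad\text{for }m\in\mathbb Z^2,\ e\cdot m\ge0. \tag{2}$$
Since half-spaces are calibrated, $L_M$ is locally perimeter minimizing above the wall.

Cover $\{|x_3-T|<1\}$ by overlapping lattice translates of a bounded slice of the cylinder. By (2), the volume fraction of $L_M$ is monotone along these slices. By the area bound, it is close to $0$ or $1$ in all but boundedly many of them. The density estimates then confine the interface at height $T$ to a strip of width independent of $M$.

By the cutting principle, the interface above $T$ lies in a slab of bounded width. After lattice translations, a subsequence of $(L_M)$ converges to an element of $\mathcal M$.

*Step 3: offsets.* By submodularity and Lemma 2.1, $\mathcal M$ is totally ordered. Its elements therefore satisfy (2) and the bounds of Step 2. The end of each $L\in\mathcal M$ is a bounded minimal graph over a half-cylinder, so it converges exponentially to a plane $\partial P_t$. We call $t$ the *offset* of $L$. Distinct minimizers have distinct offsets, by the maximum principle on the half-cylinder.

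Minimizers with bounded offsets form a compact family. No energy is lost in a limit, so the convergence of their ends is uniform. Thus the set of offsets is closed and periodic, and $L$ depends continuously on its offset.

*Step 4: if all offsets occur, $e$ is free.* The interfaces $\Sigma_t$ are then disjoint and cover $\overline{\Omega_p}$. Write those near $\Sigma_0$ as graphs over it, using a transverse field tangent to the wall and equal to $n^e$ at large heights. We work in a Hölder space of exponentially decaying functions plus constants. There the linearization of (1) is a Fredholm Robin problem for the Jacobi operator.

Normalized differences of the ordered graphs converge, along a subsequence, to a nonzero nonnegative element of the kernel. Any such element is positive up to the wall. It also has a positive limit at infinity, because it is superharmonic. Sliding one kernel element under a multiple of this one shows that the kernel has dimension one.

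By Lyapunov–Schmidt reduction, all nearby solutions lie on a smooth curve, along which the offset is a coordinate. The $\Sigma_t$ fill this curve and move with positive normal velocity. Hence $\Theta^e=t$ on $\Sigma_t$ has the required properties.

*Step 5: a gap produces hysteresis.* Since $e$ is not free, we can choose $t_1<t_2$ which are not offsets, with an offset between them. For large $T$, the interfaces of all minimizers stay a positive distance from $\partial P_{t_1}\cup\partial P_{t_2}$ in $\{x_3>T-1\}$.

Let $\Psi_\vartheta$ be the horizontal shear above height $T$ which turns each $P_{t_i}$ into a half-space $P_i^\vartheta$ of normal $n(e,\vartheta)$. Below height $T$ it is the identity. By the direct method, the functional
$$E_\vartheta(L)=\int_{\partial^*L\cap\Omega_p}(1-X_\vartheta\cdot\nu)+\int_{L\setminus P_1^\vartheta}\operatorname{div}X_\vartheta$$
has a minimizer $L_\vartheta$ under the constraint $P_1^\vartheta\subset L\subset P_2^\vartheta$ in $\{x_3>T\}$. Under admissible compact perturbations, $E_\vartheta$ varies like $J$. Moreover, as $\vartheta\to\bar\theta$,
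$$|E_\vartheta(\Psi_\vartheta L)-E(L)|\le o(1)(1+E(L))$$
for sets $L$ admissible at $\bar\theta$. Indeed, the area between heights $T$ and $T+2$ is at most $C(1+E(L))$. Above that region, the two integrands vanish nondegenerately at corresponding normals, and their ratio tends to $1$.

Along any sequence $\vartheta\to\bar\theta$, a subsequence of $(L_\vartheta)$ therefore converges to an element of $\mathcal M$ without loss of energy. By the isoperimetric inequality, the convergence holds in $L^1(\{x_3<T+1\})$.

Near the first obstacle we may add liquid, and near the second we may remove it. The resulting one-sided density estimates keep the interface of $L_\vartheta$ a fixed distance from the obstacles up to height $T+\frac12$. The cutting principle, applied to $E_\vartheta$, extends this to all greater heights.

Thus $L_\vartheta$ minimizes $J$ in small balls when $\vartheta$ is close to $\bar\theta$. Its interface is bounded below height $T$ by the density estimates, so it is the required equilibrium. ∎

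## 3. Estimates which are uniform in the direction

In Sections 3–6 every rational direction is assumed free. Constants are independent of the direction unless stated otherwise. Put
$$\nu^e=\frac{\nabla\Theta^e}{|\nabla\Theta^e|},\qquad a=\frac1{|\nabla\Theta^e|}.$$
The field $\nu^e$ is divergence-free and calibrates the *leaves* $\{\Theta^e=t\}$, which are therefore minimizing in $\Omega$. On each leaf, $a$ is a positive Jacobi field satisfying the linearized Young condition, and $\partial_\nu\nu=-\nabla_\Sigma\log a$.

Take $X$ as in Section 2, with $T$ fixed. The field $\nu^e-X$ is divergence-free and tangent to the wall, so
$$\int_{\Omega/\mathbb Z^2}\big(|\nabla\Theta^e|-X\cdot\nabla\Theta^e\big)=\int_{\Omega/\mathbb Z^2}(\nu^e-X)\cdot n^e\le\int_{\Omega/\mathbb Z^2}(1-X\cdot n^e)\le C.$$
The coarea formula and the density estimates now bound the oscillation of $\Theta^e$ on a period cell below height $T$. The maximum principle on the leaves then gives $|\Theta^e-n^e\cdot x|\le C$ everywhere.

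By $\varepsilon$-regularity, the leaves are graphs above a uniform height. If $A$ denotes their second fundamental form, then for large $x_3$
$$|\nu^e-n^e|\le C/x_3,\qquad |A|\le C/x_3^2. \tag{3}$$
In particular, limits of leaves bound tame minimizers and are connected.

Since $\overline{\Omega_p}$ is diffeomorphic to $(\Sigma/\mathbb Zp)\times\mathbb R$, each leaf $\Sigma$ covers a half-cylinder. Let $s$ be the harmonic function on $\Sigma$ which vanishes on $\partial\Sigma$ and satisfies $|s-x_3/\sin\bar\theta|\le C$. With a conjugate function $v$, it gives a conformal coordinate $w=s+iv$ from $\Sigma$ onto $\overline{\mathbb H}$, where $\mathbb H=\{s>0\}$. We orient $v$ so that $\partial_v=\partial_s\times\nu$.

The conformal factor is bounded above and below. At large heights this follows from gradient estimates. At bounded heights it follows from compactness, Hurwitz's theorem and Hopf's lemma. In these coordinates, Harnack's inequality for the Robin problem gives
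$$\Delta a+Va=0,\qquad 0\le V\le\frac C{(1+s)^4},\qquad |\nabla\log a|\le\frac C{1+s}, \tag{4}$$
where $V$ is $|A|^2$ times the area density.

**Proposition 3.1.** *Let $e_n\to e$ and $x_n\to x$, with $e_n$ rational. The leaves of direction $e_n$ through $x_n$ converge to a limit which depends only on $(e,x)$.*

**Proof.** *Rational $e$.* Let $L$ be a subsequential limit, and choose $C$ such that $|\Theta^e|<C$ on its interface. Let $\xi$ be a logarithmic cutoff equal to $-C$ in $B_r$ and to $C$ outside $B_R$. Set $G=\{\Theta^e<\xi\}$.

Compare $L$ with $L\cap G$, using the integrand $1-\nu^e\cdot\nu$. Its integral over $\partial L\cap\Omega\cap B_r$ is at most its integral over $\partial G\cap\Omega$. The latter is at most
$$C_e\int_{\partial G}|\nabla\xi|^2\le \frac{C_e}{\log(R/r)}.$$
Letting $R\to\infty$ gives $\nu=\nu^e$. So the limit is the leaf of direction $e$ through $x$.

*Irrational $e$.* We use an exchange and sliding argument in the spirit of Bangert [4]. Let $L,L'$ be tame minimizers of direction $e$ which satisfy (2). It suffices to prove that they are nested.

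Suppose first that
$$L\subset L'+m\quad\text{whenever }e\cdot m>0. \tag{5}$$
The lattice translates of $L\setminus L'$ are then disjoint. Hence its volume below a large height $h$ is $O(h)$.

Replace $(L,L')$ by $(L\cap L',L\cup L')$ up to heights of order $h$. In the graph region, return to the original graphs $u,u'$ through
$$u-\phi(u-u')^+,\qquad u'+\phi(u-u')^+,$$
where $\phi$ is a cutoff with $|\nabla\phi|\le C/h$. By convexity of the area and (3), this increases the total energy by at most $Ch^{-2}\int(u-u')^+\le C/h$, the integral being taken over the transition region.

The exchanged set has finite volume, so the exchange can be stopped laterally at arbitrarily small cost. Any compact improvement of $L\cup L'$ would therefore contradict the minimality of $L$ and $L'$. Lemma 2.1 shows that $L$ and $L'$ are nested.

In general, let $t_0=\inf\{e\cdot m:L\subset L'+m\}$, and choose $m_j$ with $e\cdot m_j<t_0$ and $e\cdot m_j\to t_0$. By the maximum principle for bounded graphs, $L\setminus(L'+m_j)$ contains a point of bounded height. Let $l_j\in\mathbb Z^2$ move this point into a fixed cell. Along a subsequence,
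$$e\cdot l_j\to\tau,\qquad L+l_j\to\bar L,\qquad L'+m_j+l_j\to\bar L'.$$
The pair $(\bar L,\bar L')$ satisfies (5), so it is nested. If $\bar L\subset\bar L'$, the interfaces touch at the limit point and the sets are equal. Thus $\bar L'\subset\bar L$ in every case.

Given $m$ with $e\cdot m<t_0$, choose $l\in\mathbb Z^2$ with $\tau<e\cdot l<\tau+t_0-e\cdot m$. Then
$$L'+m+l\subset\bar L'\subset\bar L\subset L+l.$$
Consequently $L'\subset L$ if $t_0>0$. If $t_0<0$ then $L\subset L'$, and if $t_0=0$ then (5) holds. ∎

## 4. Two lemmas on Jacobi fields

In this section $(V,a)$ is any smooth pair on $\overline{\mathbb H}$ satisfying (4), with $a>0$. A *solution* means a solution of $\Delta\psi+V\psi=0$. Two solutions $f,\psi$ have a *stream function* $k$, defined up to a constant by
$$k_s=f\psi_v-\psi f_v,\qquad k_v=\psi f_s-f\psi_s .$$
Where $f\ne0$, it satisfies $\operatorname{div}(f^{-2}\nabla k)=0$, and the same holds with $\psi$ in place of $f$.

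**Lemma 4.1.** *For $\phi\in C_c^\infty(\mathbb H)$,*
$$\mathcal Q(\phi):=\int|\nabla\phi|^2-V\phi^2\ge c\int\big(|\nabla\phi|^2+s^{-2}\phi^2\big). \tag{6}$$
*Moreover, there is a solution $\rho$ with $1\le\rho\le C$.*

**Proof.** We have $\mathcal Q(\phi)=\int a^2|\nabla(\phi/a)|^2$. Poincaré's inequality in $s$ gives $\mathcal Q(\phi)\ge c(s_0)\int_{s<s_0}\phi^2$. For large $s_0$, Hardy's inequality absorbs $V$ on $\{s>s_0\}$. This proves (6).

Take logarithmic cutoffs $\zeta_1(s),\zeta_2(s)$ with $\zeta_1^2+\zeta_2^2=1$, where $\zeta_2=0$ for $s<s_0$ and $\zeta_1=0$ for $s>s_0^2$. Given $\varepsilon>0$, (6) and the angular Poincaré inequality give, for large $s_0$,
$$(1+\varepsilon)\mathcal Q(\phi)\ge\mathcal Q(\zeta_2\phi)\ge(1-\varepsilon)\int\frac{\zeta_2^2\phi^2}{|w-w_0|^2},\qquad w_0\in\partial\mathbb H.$$
Using (6) for $\zeta_1\phi$, we obtain $\int(M+|w-w_0|)^{-2}\phi^2\le\frac43\mathcal Q(\phi)$ for large $M$.

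Let $u\ge0$ solve $-\Delta u-Vu=V$ in a large half-disc, with zero boundary values. Put $\mu=(M+|w-w_0|)^{-3/4}$. Since $\int s^2V^2\mu^2\le C$, testing with $\mu^2u$ gives
$$\mathcal Q(\mu u)=\int|\nabla\mu|^2u^2+\int V\mu^2u\le\tfrac34\mathcal Q(\mu u)+C\mathcal Q(\mu u)^{1/2}.$$
As $w_0$ is arbitrary, $u$ is uniformly bounded on $\{s\le s_0\}$. The supersolution $C(2-1/s)$ bounds it on $\{s\ge s_0\}$. Exhaust $\mathbb H$ by half-discs and set $\rho=1+\lim u$. ∎

**Lemma 4.2.** *Let $\psi\in C^1(\overline{\mathbb H})$ be a solution with $a\psi_s=\psi a_s$ on $\partial\mathbb H$. Suppose that $\psi(Rw)/R\to0$ locally uniformly in $\mathbb H$ as $R\to\infty$. Suppose also that, for some $q$,*
$$|\psi(w)|\le CR(R/s)^q\qquad\text{for }|w|\le R,\ R\ge1. \tag{7}$$
*Then $\psi/a$ is constant.*

**Proof.** Let $k$ be the stream function of $(a,\psi)$ which vanishes on $\partial\mathbb H$. The function $\chi=k/a$ satisfies
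$$\Delta\chi=(2|\nabla\log a|^2+V)\chi.$$
So $|\chi|$, extended by zero, is subharmonic in the plane. Set
$$a_R(w)=\frac{a(Rw)}{a(R)},\qquad \chi_R(w)=\frac{\chi(Rw)}R,\qquad k_R=a_R\chi_R,\qquad M_R=|k_R(1)|.$$
On $\mathbb H\cap B_4$, the functions $a_R^{\pm1}$ and $|\nabla k_R|$ are bounded by a fixed power of $1/s$. Also $\nabla k_R\to0$ locally in $\mathbb H$. Hence $|\chi_R|\le C(M_R+o(1))s^{-q'}$ there, for some $q'$.

A subharmonic function bounded by $|s|^{-q'}$ in $B_4$ is bounded by $C(q')$ in $B_3$ (Domar [13]). Comparison with a harmonic function in the half-disc then gives
$$|\chi_R|\le C(M_R+o(1))\,s\quad\text{in }\mathbb H\cap B_2. \tag{8}$$

Since $a_R$ is superharmonic and $a_R(1)=1$, we have $\int_{-1}^1a_R(s+iv)\,dv\le C$ for $s\le\frac12$. Multiply (8) by $a_R$ and integrate in $v$ at a fixed small $s$. We get $M_R\le CsM_R+o(1)$, so $M_R\to0$. Scaling (8) back gives $\chi=0$. ∎

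By the Ahlfors–Heins theorem [1], a positive superharmonic function $f$ on $\mathbb H$ satisfies $f(Rw)/R\to s\inf(f/s)$ on almost every ray. For $a$, the convergence is locally uniform by (4), and (7) holds.

It follows that two positive solutions $a,\tilde a$ satisfying (4) and the same Robin condition are proportional. Indeed, if $\inf(a/s)=0$, apply Lemma 4.2 with their roles exchanged. Otherwise, apply it to a suitable $\tilde a-ca$.

On the limit leaf in Proposition 3.1, the limit of $\partial_\nu\nu=-\nabla_\Sigma\log a$ is therefore uniquely determined. Together with (3) and (4), this proves the following.

**Corollary 4.3.** *The map $(e,x)\mapsto(\nu^e(x),\nabla\nu^e(x))$ is uniformly continuous, for rational $e$ and $x\in\overline\Omega$.*

## 5. The comparison of two nearby foliations

Let $e,e'$ be rational, with $e'$ obtained from $e$ by a small positive rotation. Primes refer to $e'$. On a leaf $\Sigma$ of direction $e$, put
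$$Z=\nu'-(\nu\cdot\nu')\nu=a'\nabla_\Sigma\Theta'.$$
Let $b'=-\partial_{\nu'}\nu'$. From $\nu'=a'\nabla\Theta'$ and $\operatorname{div}\nu'=0$ we obtain
$$\operatorname{curl}_\Sigma Z=b'\wedge Z,\qquad \operatorname{div}_\Sigma Z=-b'\cdot Z+O(|\nabla\nu'||Z|^2).$$

On $\partial\Sigma$, Young's law gives $Z\cdot\partial_s=(1-\nu\cdot\nu')|\partial_s|\cot\theta$. Extend $|\partial_s|\cot\theta$ to a uniformly smooth function $\kappa$ supported in $\{s\le1\}$. Define
$$z_1=Z\cdot\partial_s-(1-\nu\cdot\nu')\kappa,\qquad z_2=Z\cdot\partial_v,\qquad z=(z_1,z_2),\qquad \omega=z_2+iz_1.$$
Then $\omega$ is real on $\partial\mathbb H$, and $|\omega|$ is comparable to $|\nu'-\nu|$. By (3), (4) and Corollary 4.3,
$$|\partial_{\bar w}\omega|\le\frac{C|\omega|}{1+s},\qquad |\operatorname{div}(az)|+a^2|\operatorname{curl}(z/a)|\le o(1)\,a|\omega|. \tag{9}$$
Here $o(1)$ is uniform as $|e'-e|\to0$.

**Lemma 5.1.** *The function $\omega$ has no zero and is positive on $\partial\mathbb H$. Its logarithm has a modulus of continuity independent of $e$, $e'$ and $\Sigma$. Each level set of $\Theta'|_\Sigma$ is a single arc from $\partial\mathbb H$ to infinity.*

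**Proof.** The function $\omega$ is periodic in $v$. As $s\to\infty$, it tends to a constant with positive real part. Reflect it across $\partial\mathbb H$. By (9) and the similarity principle [3], its zeros are isolated and have positive index. The total index on the cylinder is zero, so there are none.

The function $\Theta'$ increases over one period in $v$, which fixes the sign of $\omega$ on the boundary. Since $\log\omega$ is bounded, the Cauchy–Pompeiu formula gives
$$|\log\omega(w)-\log\omega(w_0)|\le C\int_{\mathbb C}\frac{|w-w_0|\,d^2\xi}{(1+|\operatorname{Re}\xi|)\,|\xi-w|\,|\xi-w_0|}.$$
This is the required modulus.

Finally, $\Theta'|_\Sigma$ has no critical point. It differs from a linear function of $v$ by a periodic function, and it increases strictly in $v$ for $s=0$ and for large $s$. The description of its level sets follows. ∎

Define
$$W(v)=(a\omega)(iv)>0,\qquad k(s+iv)=\int_0^s(az_2)(t+iv)\,dt .$$
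The next statement says that $k$ is an almost nonnegative potential for $\nu'-\nu$.

**Proposition 5.2.** *There are $r,C>0$ such that $k\ge sW/2$ for $s\le r$. For each fixed $S$, the following estimates hold uniformly on $\{s\le S\}$ as $|e'-e|\to0$:*
$$a|\nu'-\nu|\le C_SW,\qquad a\,\nu\times(\nu'-\nu)=\nabla_\Sigma k+o(1)W, \tag{10}$$
$$s\,a|\nu'-\nu|\le Ck+o(1)W. \tag{11}$$

**Proof.** The first assertion and (10) follow from Lemma 5.1, (4) and (9), since $k_v=-az_1+o(1)W$.

We prove (11) by compactness. Take any sequence with $|e_n'-e_n|\to0$, and normalize $a_n(0)=1$. Put $\delta_n=\omega_n(0)$. Along a subsequence, the leaves converge up to lattice translations, and $a_n$ and $z_n/\delta_n$ converge locally uniformly. By (9), the last limit has the form $a\nabla\eta$, where $a\eta$ is a solution and
$$\nabla\eta\ne0\ \text{ in }\overline{\mathbb H},\qquad \eta_s=0<\eta_v\ \text{ on }\partial\mathbb H.$$
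Normalize $\eta(0)=0$. The limit of $k_n/\delta_n$, again written $k$, is the stream function of $(a,a\eta)$ which vanishes on $\partial\mathbb H$.

It suffices to show that $k\ge0$. Indeed, the gradient estimate for $\Delta k=2\nabla\log a\cdot\nabla k$ then gives $s|\nabla k|\le Ck$, with $C$ independent of $S$.

Let $\rho$ be given by Lemma 4.1. For $c\in\mathbb R$, put $\psi_c=a(\eta-c)$, and let $\beta_c$ be a stream function of $(\rho,\psi_c)$. Take $\beta_0(0)=0$. The map
$$G_c=\psi_c/\rho-i\beta_c$$
is quasiregular. Orient the zero curves of $\psi_c$ by $(\eta_v,-\eta_s)$. Both $k$ and $\beta_c$ increase strictly along them.

*Step 1: $\beta_c$ is injective on $\{\psi_c=0\}$, and $G_0$ omits the ray $i(0,\infty)$.*

Fix a zero $w_1\in\mathbb H$ of $\psi_c$. Let $\Sigma_n'$ be the leaf of direction $e'_n$ through the corresponding point of $\Sigma_n$. By Lemma 5.1, it meets $\Sigma_n$ along a single arc $\gamma_n$.

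Let $d_n$ be the signed distance to $\Sigma'_n$, restricted to $\Sigma_n$. On compact subsets of $\mathbb H$, Corollary 4.3 gives
$$\nabla d_n=z_n+d_n\nabla\log a_n+o(\delta_n+|d_n|).$$
Hence $d_n/\delta_n\to\psi_c$ in $C^1_{\rm loc}(\mathbb H)$.

Take two distinct zeros of $\psi_c$ in $\mathbb H$. Choose a compact simple path $\sigma\subset\mathbb H$ passing through both and transverse to $\{\psi_c=0\}$. Along a subsequence, $\gamma_n$ visits the finitely many crossing points in a fixed order. We claim that $\beta_c(w')<\beta_c(w'')$ whenever $w',w''$ are consecutive in this order.

The corresponding pieces of $\gamma_n$ and $\sigma$ bound a Jordan domain $O_n$. By Lemma 5.1, $\gamma_n$ meets a thin strip along $\partial\mathbb H$ only in its initial piece. Thus $O_n\subset\{s\ge r_1\}$ for some $r_1>0$. We next check that
$$|\Delta d_n+V_nd_n|\le o(1)\big(s^{-2}|d_n|+s^{-1}|\nabla d_n|\big)\quad\text{in }O_n. \tag{12}$$

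Every point $s+iv$ of $O_n$ lies above a point $s_1+iv$ of $\partial O_n$, with $s_1<s$, at which $d_n=o(1)$. For bounded $s$, Proposition 3.1 shows that the two leaves are smoothly close there. For large $s$, the slab bounds give $|d_n|\le C+o(1)s$. In both regions $d_n$ is smooth, and the minimality of the two leaves gives
$$\Delta_{\Sigma_n}d_n=-\frac{|A'|^2d_n}{1-|A'|^2d_n^2/2}+O(|A'||\nabla d_n|^2).$$
Here $A'$ is evaluated at the nearest point of $\Sigma_n'$. Smooth closeness yields (12) for bounded $s$, and (3) yields it for large $s$.

Apply (6) to $d_n1_{O_n}$, multiplied by a fixed cutoff which vanishes near $\sigma$ and equals $1$ outside a compact subset of $\mathbb H$. Absorbing the errors in (12), we obtain
$$\int_{O_n}|\nabla d_n|^2+s^{-2}d_n^2\le C\delta_n^2. \tag{13}$$

Let $\phi\ge0$ have bounded support and equal $1$ near $\sigma$. Apply Green's formula on $O_n$ to $\phi(\rho\nabla d_n-d_n\nabla\rho)$.

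- The integrand along $\gamma_n$ has constant sign. The part near $w'$ contributes at least $c_0\delta_n$, with $c_0>0$ independent of $\phi$.
- With the same orientation, the path $\sigma$ contributes $\delta_n(\beta_c(w')-\beta_c(w'')+o(1))$.
- The interior terms are bounded by $\delta_n(C\|\nabla\phi\|_{L^2}+o(1))$, by (12), (13) and $|\nabla\rho|\le C/s$.

Therefore
$$\beta_c(w'')-\beta_c(w')\ge c_0-C\|\nabla\phi\|_{L^2}.$$
A logarithmic cutoff proves the claim, and injectivity follows. For $c=0$, any given zero is preceded by points of the initial arc near the origin. So $\beta_0>0$ at every interior zero of $\psi_0$.

*Step 2: $\beta_c$ is unbounded along every infinite end of a zero curve.*

By Stoïlow factorization [3], $G_c$ is a holomorphic function composed with a quasiconformal self-map of $\mathbb H$ fixing $\infty$. Such a self-map is a hyperbolic quasi-isometry and preserves nontangential approach.

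By Step 1, $G_c$ omits two finite values near infinity. Suppose it has a finite limit along a curve going to infinity. By Lindelöf's theorem, it has the same limit in every closed subsector. Hence $\psi_c(Rw)/R\to0$ locally uniformly.

On the positive real axis, $a(R)=O(R)$ and $\nabla(G_c-G_0)$ is bounded for $R\ge1$. Thus $G_0(R)=O(R)$. Since $G_0$ omits a ray, a rotated square root of it takes values in a half-plane. The Schwarz–Pick lemma and the factorization then give
$$|G_0(w)|\le C|G_0(R)|(R/s)^q\qquad\text{for }|w|\le R.$$
So $\psi_c$ satisfies (7). Lemma 4.2 makes $\eta$ constant, a contradiction.

*Step 3: positivity.* By Steps 1 and 2, every nonempty level set of $\eta$ is either one half-line starting on $\partial\mathbb H$, or one complete line in $\mathbb H$. Let $(\eta_-,\eta_+)$ be the range of $\eta$ on $\partial\mathbb H$. Then $k\ge0$ on $\{\eta_-\le\eta\le\eta_+\}$.

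Suppose that $D=\{\eta>\eta_+\}$ is nonempty. It is bounded by one line $\ell$, on which $k\ge0$. The solution $\psi=\psi_{\eta_+}$ is positive in $D$ and vanishes on $\ell$.

Exhaust $D$ by domains $D_j$, each bounded by an arc of $\ell$ and a smooth crosscut. Let $a_j$ be the solution in $D_j$ with data $\zeta_ja$ on $\ell$ and $0$ on the crosscut, where the cutoffs $\zeta_j$ increase to $1$. Then $0<a_j\le a$, and $a-\lim a_j$ is a nonnegative solution vanishing on $\ell$.

This difference is a multiple of $\psi$. To see this, divide by $\rho$ and map $D$ conformally onto a half-plane. The equation becomes uniformly elliptic in divergence form. By the boundary Harnack principle [7], its nonnegative solutions with zero boundary values are proportional.

Let $k_j$ be a stream function of $(a_j,\psi)$. It satisfies the maximum principle in $D_j$. It increases along $\ell$, and it is monotone along the crosscut. Its minimum is therefore attained at the initial point of the arc of $\ell$. Since $0\le dk_j\le dk$ along $\ell$ and $k\ge0$ there,
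$$k_j(w)-k_j(w_*)\ge-k(w_*)\qquad\text{for }w\in D_j,\ w_*\in\ell\cap\partial D_j.$$
The left-hand side tends to $k(w)-k(w_*)$, because a multiple of $\psi$ contributes nothing to the stream function. Hence $k\ge0$ in $D$. The region $\{\eta<\eta_-\}$ is treated in the same way. ∎

## 6. Proof of the main results

We now sum over all directions. The resulting inequality plays the role of the integrated Riccati equation in [17] and of Mukhometov's identity [23]. It is combined with the logarithmic cutoff familiar from two-dimensional Liouville theorems, as in [5].

Partition $S^1$ by rational directions $e^j$ in positive cyclic order, and write $\nu^j=\nu^{e^j}$. Let $k$ and $W$ be the functions of Section 5 for the pair $(e^j,e^{j+1})$. For a quantity $f$ defined on the leaves of each direction, set
$$\langle f\rangle=\sum_j\int dt\int_{\{\Theta^{e^j}=t\}/\mathbb Zp^j}f\,d\mathcal H^2=\sum_j\int_{\Omega/\mathbb Z^2}\frac fa\,dx,$$
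where $t$ runs over one period. We fix a large height $S$. Below, $o(1)$ refers to the mesh tending to zero with $S$ fixed.

*Step 1: the contribution of the wall.* On $\partial\Omega$, the vector $\nu^{j+1}$ is obtained from $\nu^j$ by a rotation about $N$ through a small angle $\alpha_j$. By Lemma 5.1, $\alpha_j>0$. By Corollary 4.3, $\sum_j\alpha_j=2\pi m$ for an integer $m\ge1$ independent of the point and of the sufficiently fine partition.

On the wall, $W\,dv\,dt=(1+o(1))\alpha_j\sin^2\theta\,d\mathcal H^2$. The total mass of $W$ is therefore bounded, and the errors in Proposition 5.2 sum to $o(1)$. In particular, (11) allows us to replace $k$ by $k^+$ in the integrals below.

Define the periodic vector field
$$\Lambda=\sum_j\nu^j\times\nu^{j+1}.$$
On the wall, the $\nu^j$ run $m$ times around the circle $\{\nu\cdot N=\cos\theta\}$. Hence
$$\Lambda=2\pi m\sin^2\theta\,N+o(1)\quad\text{on }\partial\Omega. \tag{14}$$

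*Step 2: $k$ grows at most linearly on average.* Fix $h_0$ so large that $|\nabla_\Sigma x_3|\ge c$ for $x_3\ge h_0$. For $h\ge h_0$, put
$$K(h)=\sum_j\int dt\int_{\{\Theta^{e^j}=t,\ x_3=h\}/\mathbb Zp^j}k\,|\nabla_\Sigma x_3|\,d\mathcal H^1 .$$
Since $x_3$ is harmonic on the leaves, (10) gives
$$K'(h)=\int_{\mathbb T^2}\Lambda_3(x',h)\,dx'+o(1).$$

In $\Lambda=\sum_j\nu^j\times(\nu^{j+1}-\nu^j)$, replace the first factor by $n^{e^j}$ and sum by parts. By (3),
$$|\Lambda|\le2\pi+\frac C{x_3}\sum_j|\nu^{j+1}-\nu^j|.$$
Together with (11), this gives $K'(h)\le2\pi+Ch^{-2}K(h)+o(1)$. Also $K(h_0)\le C$. By Gronwall's lemma,
$$K(h)\le Ch+o(1)\qquad\text{for }h_0\le h\le S, \tag{15}$$
with $C$ independent of $S$.

*Step 3: the horizontal divergence of $\Lambda$.* For $i=1,2$, summation by parts gives
$$\partial_i\Lambda=\sum_j(\partial_i\nu^j+\partial_i\nu^{j+1})\times(\nu^{j+1}-\nu^j).$$
Let $\phi(x_3)$ equal $1$ for $x_3\le h_0$, equal $\log(S/x_3)/\log(S/h_0)$ on $[h_0,S]$, and vanish beyond $S$. The vector $\partial_i\nu$ is tangent to the leaves. Corollary 4.3 and (10) therefore give
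$$\int_{\Omega/\mathbb Z^2}\phi^2\,\partial_i\Lambda_i=-2\big\langle\phi^2\nu_i\,\partial_i\nu\cdot\nabla_\Sigma k\big\rangle+o(1). \tag{16}$$

Since $\operatorname{div}\nu=0$, we have $\operatorname{div}_\Sigma(\partial_i\nu)=\partial_\nu\nu\cdot\partial_i\nu$. Since $A$ is symmetric, we have $\nabla_\Sigma\nu_i=\partial_i\nu-\nu_i\partial_\nu\nu$. It follows that
$$\operatorname{div}_\Sigma(\nu_i\,\partial_i\nu)=|\partial_i\nu|^2 .$$
Integrate by parts on each leaf, using $k=0$ on its boundary. The right-hand side of (16) becomes
$$2\big\langle k\big(\phi^2|\partial_i\nu|^2+2\phi\,\nu_i\,\partial_i\nu\cdot\nabla_\Sigma\phi\big)\big\rangle+o(1).$$

On the left-hand side of (16), $\phi$ depends only on $x_3$. So that side equals $-\int_{\partial\Omega/\mathbb Z^2}\Lambda_iN_i$. Summing over $i=1,2$ and using (14), Young's inequality and (15), we obtain
$$
\begin{aligned}
2\pi m\int_{\partial\Omega/\mathbb Z^2}&\sin^2\theta\,(1-N_3^2)+\big\langle k^+\phi^2(|\partial_1\nu|^2+|\partial_2\nu|^2)\big\rangle\\
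&\le4\int_{h_0}^SK(h)\phi'(h)^2\,dh+o(1)\le\frac C{\log(S/h_0)}+o(1).
\end{aligned}\tag{17}
$$

*Step 4: conclusion.* Let the mesh tend to zero, and then let $S\to\infty$. The first term of (17) must vanish. Thus $N$ is vertical and $g$ is constant.

Suppose that $\partial_i\nu^e(x_0)\ne0$ for some $i\in\{1,2\}$, some rational $e$ and some $x_0\in\partial\Omega$. By Corollary 4.3, this derivative is bounded away from zero near $x_0$, for all directions in a short arc $[e^-,e^+]$ with rational endpoints. Include these endpoints in the partitions.

Since $k\ge sW/2$ near the wall, the second term of (17) is at least a fixed multiple of
$$\int_{\partial\Omega\cap B_{r'}(x_0)}\ \sum_{e^-\le e^j<e^+}\alpha_j$$
for some $r'>0$. The sum is the angle of rotation from $\nu^{e^-}$ to $\nu^{e^+}$. It is positive by Lemma 5.1, and depends neither on the partition nor on $S$. This contradicts (17).

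Hence $\nu^e$ is constant on the flat wall, and so is $\cos\theta=\nu^e_3$. This proves Theorem 1.2. Theorem 1.1 follows from it and Proposition 2.2. ∎

## 7. On extensions and limitations

The square lattice plays no special role: the proof applies to any lattice of horizontal periods.

The argument gives no explicit lower bound for $\varepsilon$ and does not identify the direction $e$. It uses the fact that the interfaces are two-dimensional, through conformal coordinates and logarithmic cutoffs. Nonsmooth walls, and walls which trap one of the fluids and so violate (H2), are not covered.

## 8. A discussion of the assumptions, and the example of striped walls

We first justify the sufficient condition for (H2). Put $f=\cos\theta\sqrt{1+|\nabla g|^2}$, whose mean on $\mathbb T^2$ is $\cos\bar\theta$, and assume $|f|<1$. Solve $\Delta u=f-\cos\bar\theta$ on $\mathbb T^2$. Let $\zeta(x_3)$ equal $1$ near the wall and decrease sufficiently slowly to $0$. Then
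$$Y=\big(-\zeta'\nabla u,\ \cos\bar\theta+\zeta(f-\cos\bar\theta)\big)$$
satisfies (H2). Theorem 1.1 thus applies to every smooth chemical pattern on a plane, whatever its contrast. It also applies to every smooth periodic graph when $\theta=\pi/2$.

In a free direction, every periodic equilibrium has apparent angle $\bar\theta$. Otherwise $\Theta^e$ would tend to $+\infty$ or to $-\infty$ along an unbounded component of its interface. It would then attain an extremum on that component, contradicting the strong maximum principle or Hopf's lemma.

Finally, suppose that $g$ and $\theta$ depend only on $x_1$ and are not both constant. For any rational $e\ne(\pm1,0)$, translations in $x_2$ move the offset of a minimizer through all of $\mathbb R$. So $e$ is free, by Step 4 of Proposition 2.2. Among rational directions, hysteresis of periodic equilibria then occurs only for contact lines parallel to the stripes. Theorem 1.1 therefore cannot be strengthened to give two non-parallel rational directions.
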